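\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\mm}{\mathcal M}
\newcommand{\bb}{\mathcal B}
\newcommand{\ee}{\mathcal E}
\newcommand{\oo}{\mathcal O}
\newcommand{\sh}[1]{\subsection*{#1}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\quad}

\title{Instantons and the diffeomorphisms of\\ connected sums of $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every diffeomorphism of a connected sum of two or three $K3$ surfaces is shown to permute the mod $2$ cohomology groups of the summands. The proof rests on a product formula for a $\Z/2$--valued instanton invariant that does not vanish on these sums.
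\end{abstract}

\section{Introduction}

This article determines how the diffeomorphisms of $K3\#K3$ and of $K3\#K3\#K3$ act on mod $2$ cohomology. The answer is that they cannot mix the summands. Theorem \ref{main} says this precisely. It is a special case of Theorem \ref{unique}, a uniqueness theorem for the connected sum decompositions of sums of spin elliptic surfaces.

Here is the setting. Let $X$ be a smooth, closed, oriented, simply connected $4$--manifold. Every automorphism of its intersection form is induced by a homeomorphism \cite{Fr}, and it is a basic problem to decide which are induced by diffeomorphisms. Wall \cite{W2} proved that all of them are when $X$ is the sum of $S^2\times S^2$ and an indefinite manifold. For the $K3$ surface, the diffeomorphisms induce a subgroup of index two \cite{M}, \cite{Bo}, \cite{D3}.

The usual obstructions to realizing an automorphism come from the Donaldson and Seiberg--Witten invariants, and these vanish on $K3\#K3$. The Bauer--Furuta invariant of $K3\#K3$ is not zero \cite{BF}, \cite{B}. However, it is supported on the spin structure, which every automorphism fixes, so its support does not show where the neck is. Thus it appears to have been unknown whether the smooth structure of $K3\#K3$ distinguishes the evident splitting of its intersection form from the many other splittings into two $K3$ lattices. It does.

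To state the result, let $Q$ denote the quadratic form on $H^2(K3;\Z/2)$ that assigns to a class half the square of an integral lift, reduced mod $2$. Let $O(Q)$ be its orthogonal group.

\begin{thm}\label{main}
Let $X$ be the connected sum of $n$ copies of the $K3$ surface, where $n=2$ or $3$. Every diffeomorphism of $X$ permutes the $n$ subspaces of $H^2(X;\Z/2)$ that are defined by the summands. The image of the diffeomorphism group in the automorphism group of $H^2(X;\Z/2)$ is exactly $O(Q)^n\rtimes S_n$.
\end{thm}

There is a consequence for the minimal genus problem.

\begin{cor}\label{spheres}
Let $X$ be as in Theorem \ref{main}. If a class in $H_2(X;\Z)$ of square $-2$ is represented by a smoothly embedded sphere, then its mod $2$ reduction lies in the homology of a single summand.
\end{cor}

For example, let $S$ be a sphere of square $-2$ in one summand and let $F$ be an elliptic fiber in another. The class $S+F$ has square $-2$ and is represented by a torus, so its minimal genus is exactly one. Yet a homeomorphism carries it to the class of $S$ \cite{W1}, \cite{Fr}. In particular, the minimal genus of a class in $K3\#K3$ is not a function of its square and divisibility, as it is in $K3$.

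Both results fail after a single sum with $S^2\times S^2$, by Wall's theorem. They also fail for the sum of two $K3$ surfaces with opposite orientations, which is a sum of copies of $S^2\times S^2$ \cite{G}. This article does not decide whether the splitting of the \emph{integral} cohomology is preserved, and it says nothing about four or more summands.

Some remarks on the proof and its antecedents follow, in two parts.

The first part concerns the method. If two $4$--manifolds have finite moduli spaces of $SO(3)$ instantons, then the corresponding moduli space on their sum is a union of copies of $SO(3)$. This space is odd dimensional, so it has no Donaldson invariant. Now restrict the connections to a $2$--sphere that crosses the neck, and consider the locus where the holomorphic type of the restriction jumps. This locus is a union of circles. It turns out to have a canonical spin structure, and so a class in $\Omega_1^{\mathrm{spin}}=\Z/2$. Each copy of $SO(3)$ contributes the generator exactly when the bundle is non-trivial on both halves of the sphere. This is how the position of the neck is detected. With three summands, two spheres are used, the circles become tori, and the invariant is their Arf invariant.

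The second part concerns earlier work. Torsion classes on spaces of connections were used by Donaldson \cite{D2}. Fintushel and Stern \cite{FS} built $\Z/2$--valued invariants from a degree one class, and Sasahira \cite{S2} gave an $SO(3)$ version using the calculations of Akbulut, Mrowka and Ruan \cite{AMR}. For the bundles used here, that degree one class does not exist, and spin bordism takes its place. Spin bordism classes of Seiberg--Witten moduli spaces were studied by Sasahira \cite{S1}, and Joyce and Upmeier \cite{JU} proposed such refinements for gauge theory in general. The idea that a torus of gluing parameters is detected by its Lie framing comes from Bauer's connected sum theorem \cite{B}. The use of jumping loci to cut down a moduli space is Donaldson's \cite{D2}, \cite{D3}, and the property of their normal bundles that is used below is akin to Barth's theta characteristic on a curve of jumping lines \cite{Ba}. Finally, the diffeomorphisms of $K3\#K3$ that act \emph{trivially} on cohomology have been studied by Kronheimer and Mrowka \cite{KM2}, Lin \cite{L} and, in the punctured case, Tilton \cite{T}.

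The article is arranged as follows.

\begin{enumerate}\small
\item Introduction
\item The invariants
 \begin{enumerate}
 \item The moduli space
 \item The index bundle
 \item Jumping loci
 \item The definition of the invariants
 \item The product formula and the uniqueness theorem
 \end{enumerate}
\item Preliminary topology
 \begin{enumerate}
 \item Proof of Proposition \ref{index}
 \item Proof of Theorem \ref{invariance}
 \end{enumerate}
\item Connected sums
 \begin{enumerate}
 \item The moduli space when the necks are long
 \item The spin structure on the space of gluing parameters
 \item Proof of Theorem \ref{product}
 \end{enumerate}
\item Implications for decompositions and diffeomorphisms
 \begin{enumerate}
 \item Proof of Theorem \ref{unique}
 \item Proofs of Theorem \ref{main} and Corollary \ref{spheres}
 \end{enumerate}
\end{enumerate}

\section{The invariants}

This section defines the invariants and then states the two principal results, Theorems \ref{product} and \ref{unique}. From here on, every closed $4$--manifold is smooth, oriented, simply connected and spin. An $SO(3)$ bundle is an oriented, Euclidean vector bundle of rank three. The cross product identifies it with its own adjoint bundle.

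\sh{a) The moduli space}

Let $X$ be a closed $4$--manifold with $b^+>1$, and fix a \emph{non-zero} class $w\in H^2(X;\Z/2)$. The square of an integral lift of $w$ is even and is well defined mod $4$; denote it by $w^2$. The $SO(3)$ bundles $P\to X$ with $w_2(P)=w$ are classified by $p_1(P)$, which can be any integer congruent to $w^2$ mod $4$. The moduli space of anti-self dual connections on $P$ has formal dimension
\begin{equation}\label{dim}
d(P)=-2p_1(P)-3(1+b^+).
\end{equation}
Its residue mod $8$ depends only on $w$ and is denoted by $d(w)$.

Suppose that $d(w)\equiv 3r \bmod 8$ with $r\in\{0,1,2\}$, and take $P$ to be the bundle with $d(P)=3r$. Then \eqref{dim} gives
\begin{equation}\label{parity}
r\equiv 1+b^+ \mod 2.
\end{equation}
Call a metric \emph{admissible} when it has the following two properties.
\begin{itemize}
\item Every anti-self dual connection on $P$ is irreducible and regular.
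\item There are no anti-self dual connections on any $P'$ with $w_2(P')=w$ and $d(P')<3r$.
\end{itemize}
For such a metric, Uhlenbeck's compactness theorem shows that the moduli space $\mm$ of $P$ is a closed manifold of dimension $3r$.

Since $w\neq0$ and $\pi_1(X)=1$, none of these bundles is flat. The generic metrics theorem \cite[Section 4.3]{DK} therefore applies. It shows that a generic metric is admissible. It also shows that a generic path between two admissible metrics has no reducible solutions and has regular parametrized moduli spaces. Those for the bundles $P'$ have dimension at most $3r-8+1<0$, so they are empty. Consequently, the parametrized moduli space for $P$ is a compact cobordism.

When $r=0$, let $D_X(w)\in\Z/2$ denote the number of points in $\mm$. This is the mod $2$ reduction of the simplest Donaldson invariant. Set $D_X(w)=0$ when $d(w)\neq0$. Since $d(w)=0$ forces $b^+\equiv3\bmod 4$, this defines $D_X(w)$ for all values of $b^+$.

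\sh{b) The index bundle}

Let $\bb$ be the space of irreducible connections on $P$ modulo the automorphism group of $P$. This group acts freely, so there is a universal $SO(3)$ bundle $\PP\to\bb\times X$. Fix a base point $x\in X$, and write $\PP_x$ for the restriction of $\PP$ to $\bb\times\{x\}$. The operators
\[
\delta_A=d_A^*\oplus d_A^+\colon\ \Omega^1(P)\to\Omega^0(P)\oplus\Omega^+(P)
\]
have a real, virtual index bundle $\Lambda\to\bb$. Its restriction to $\mm$ is canonically $T\mm$.

\begin{prop}\label{index}
The space $\bb$ and the total space of the oriented frame bundle of $\PP_x$ are both simply connected. Moreover,
\[
w_2(\Lambda)=(1+b^+)\,w_2(\PP_x).
\]
\end{prop}

The proof is in Section 3a. Together with \eqref{parity}, the proposition shows that $\Lambda-r\PP_x$ is orientable and, once oriented, has a unique spin structure. Call this the \emph{canonical} spin structure. The choice of orientation will not matter, because every bordism class below has order at most two.

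\sh{c) Jumping loci}

View $S^2$ as the Riemann sphere. A connection on a trivial $SO(3)$ bundle over $S^2$ lifts to an $SU(2)$ connection, and so defines a holomorphic bundle
\[
\ee\cong\oo(k)\oplus\oo(-k),\qquad k\geq0.
\]
Call $k$ the \emph{type} of the connection. It is upper semi-continuous. When $k\geq1$, the subbundle $L\cong\oo(k)$ is unique. The connections of type $k\geq1$ form a submanifold of real codimension $4k-2$, with normal space $H^1(\Hom(L,\ee/L))$; see \cite[Sections 7 and 14]{AB}.

Consider the case $k=1$, and denote the normal space by $\nu$. If $K$ is the canonical bundle of $S^2$, then $\Hom(L,\ee/L)\otimes K^{-1}$ has degree zero. It is therefore canonically the product bundle whose fiber is its own fiber at $\infty$. Also, $H^1(K)=\C$. Once a non-zero tangent vector at $\infty$ has been fixed, these two facts give an isomorphism
\begin{equation}\label{normal}
\nu\cong\Hom(L,\ee/L)|_\infty .
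\end{equation}
On the other hand, the line $L|_\infty$ splits $\mathfrak{su}(\ee|_\infty)$ into its diagonal and off-diagonal parts. So
\begin{equation}\label{key}
\R\oplus\nu\cong\mathfrak{su}(\ee|_\infty).
\end{equation}
The right hand side is the fiber at $\infty$ of the original $SO(3)$ bundle. The center of $SU(2)$ acts trivially on both sides, so \eqref{key} is natural under isomorphisms of $SO(3)$ bundles with connection.

\sh{d) The definition of the invariants}

Now let $r=1$ or $2$, and let $\alpha_1,\dots,\alpha_r\in H_2(X;\Z)$ be classes with $\langle w,\alpha_j\rangle=0$. Represent $\alpha_j$ by a smooth map $\sigma_j\colon S^2\to X$ that sends $\infty$ to $x$. Pulling $\PP$ back by $\sigma_j$ gives an $SO(3)$ bundle over $\mm\times S^2$ that is trivial on each sphere.

Choose, on this bundle, a smooth family of connections along the spheres. \emph{Any} family is allowed; it need not come from the instantons. The families form an affine space. By Sard's theorem, the $r$ families can be chosen to be jointly transverse to all strata of the type stratification. Let $C\subset\mm$ be the set where all $r$ connections have positive type.

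The set $C$ is closed. The condition that all types are positive and one is at least $2$ has codimension at least $2r+4$, and
\begin{equation}\label{codim}
2r+4>3r+1\qquad\text{for } r=1,2.
\end{equation}
Thus all types equal $1$ on $C$, and $C$ is a closed manifold of dimension $r$. Its normal bundle is a sum $\nu_1\oplus\dots\oplus\nu_r$, and \eqref{key} identifies each $\R\oplus\nu_j$ with $\PP_x|_C$. Hence
\begin{equation}\label{tangent}
TC\oplus r\PP_x\cong T\mm|_C\oplus\R^r .
\end{equation}
The canonical spin structure on $\Lambda-r\PP_x$ now gives a spin structure on $C$. Define
\[
q_X^w(\alpha_1,\dots,\alpha_r)=[C]\in\Omega_r^{\mathrm{spin}}=\Z/2 .
\]
Recall that the non-zero element of this group is represented by the $r$--torus with the spin structure of its translation invariant framing.

\begin{thm}\label{invariance}
The element $q_X^w(\alpha_1,\dots,\alpha_r)$ depends only on the oriented smooth manifold $X$ and the classes $w,\alpha_1,\dots,\alpha_r$.
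\end{thm}

This is proved in Section 3b.

\sh{e) The product formula and the uniqueness theorem}

\begin{thm}\label{product}
Let $X=X_0\#\cdots\#X_r$, where $r=1$ or $2$ and each $X_i$ has $b^+>0$. Let $w=w_0+\dots+w_r$, with each $w_i\in H^2(X_i;\Z/2)$ non-zero, and suppose that $d(w)\equiv3r\bmod8$. Then
\[
q_X^w(\alpha_1,\dots,\alpha_r)=\Big(\prod_{i=0}^rD_{X_i}(w_i)\Big)\,\det\big(\langle w_i,\alpha_j\rangle\big)_{1\leq i,j\leq r}.
\]
\end{thm}

The omission of $w_0$ from the determinant does not break the symmetry, since $\sum_{i=0}^r\langle w_i,\alpha_j\rangle=0$. The proof occupies Section 4.

The left hand side of the formula makes no reference to the decomposition, while the right hand side does. Comparing two decompositions leads to the next theorem. In it, $E(n)$ is the simply connected, relatively minimal elliptic surface with no multiple fibers and Euler characteristic $12n$. It is spin when $n$ is even, and $E(2)$ is the $K3$ surface.

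\begin{thm}\label{unique}
Let $X=E(2m_0)\#\cdots\#E(2m_r)$, where $r=1$ or $2$ and each $m_i\geq1$. Suppose that $X=Y_0\#\cdots\#Y_r$ is a second smooth connected sum decomposition, in which every $Y_j$ has non-zero signature. Then, after reordering,
\[
H^2(Y_i;\Z/2)=H^2(E(2m_i);\Z/2)
\]
as subspaces of $H^2(X;\Z/2)$, for each $i$.
\end{thm}

For $X=K3\#K3$, the signature hypothesis holds whenever neither $Y_j$ is a homotopy sphere. This is because a spin $4$--manifold with signature $-32$ has $b^+\geq6$ \cite{FKM}. Theorem \ref{unique} is proved in Section 5a.

\section{Preliminary topology}

\sh{a) Proof of Proposition \ref{index}}

\step{Step 1} This step computes the fundamental groups. The result for $\bb$ is known \cite{AMR}, but the argument is short. The space of irreducible connections is weakly contractible. So it is enough to show that the automorphism group $\mathcal G$ of $P$ is connected, and likewise the subgroup $\mathcal G_x$ of automorphisms that are the identity at $x$. Since $\mathcal G/\mathcal G_x=SO(3)$, only $\mathcal G_x$ need be considered.

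As $X$ is simply connected, an element of $\mathcal G_x$ lifts to a section of the associated bundle of groups $SU(2)$, equal to $1$ at $x$. This bundle is the unit sphere bundle of $\R\oplus P$. Make the section transverse to $-1$. The preimage of $-1$ is then an oriented link in $X-\{x\}$ whose normal bundle is identified with $P$. By the Pontryagin--Thom construction, the section is homotopic to $1$ relative to $x$ if this link bounds a surface in $(X-\{x\})\times[0,1)$ over which the identification extends.

The link does bound a connected, oriented surface. The obstruction to extending the identification lies in $\pi_1(SO(3))=\Z/2$. Tubing the surface to a closed surface $\Sigma$ changes the obstruction by $\langle w_2(X)+w,\Sigma\rangle$. Since $w_2(X)=0$ and $w\neq0$, the obstruction can be removed.

\step{Step 2} This step computes $w_2(\Lambda)$. It is enough to do so over a closed surface that maps to $\bb$. Let $S^\pm$ be the spinor bundles of $X$. For a quaternionic vector bundle $V\to X$, the Dirac operator
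\[
\Gamma(S^-\otimes_\C V\otimes_\R P)\to\Gamma(S^+\otimes_\C V\otimes_\R P)
\]
has a real structure, and so a real index bundle $\Lambda(V)$. This is additive in $V$, and $\Lambda=\Lambda(S^+)$.

In the quaternionic $K$--theory of $X$, write
\[
S^+=\mathbb H+c\,\beta,\qquad c=c_2(S^+)=-\tfrac14(2\chi+3\tau).
\]
Here $\chi$ and $\tau$ are the Euler characteristic and signature, and $\beta$ is the class of rank zero with $c_2=1$ that is supported in a ball about $x$.

The bundle $\Lambda(\mathbb H)$ is the real bundle underlying the quaternionic index of the Dirac operator coupled to $P$. Hence $w_1$ and $w_2$ vanish on it. Over the ball, $\PP$ is isomorphic to the pull-back of $\PP_x$, and the Dirac operator coupled to $\beta$ alone has real index $\pm1$. The index theorem for real families \cite{AS} therefore gives $\Lambda(\beta)=\pm\PP_x$. Thus $w_2(\Lambda)=c\,w_2(\PP_x)$. Finally, $-c=1+b^++\tau/4$, and $\tau$ is divisible by $8$. \qed

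\sh{b) Proof of Theorem \ref{invariance}}

Consider two sets of choices. Join the metrics by a generic path. As explained in Section 2a, this gives a compact cobordism $\mathcal W\subset\bb\times[0,1]$ of dimension $3r+1$. Join the base points by a path $x_s$. Since $\pi_2(X)=H_2(X;\Z)$, the two versions of $\sigma_j$ are joined by a homotopy that sends $\infty$ to $x_s$. Pull $\PP$ back to $\mathcal W\times S^2$ by this homotopy, and extend the given families of connections from $\partial\mathcal W$ to jointly transverse families on $\mathcal W$.

By \eqref{codim}, the set where all types are positive is a compact cobordism between the two versions of $C$, and all types equal $1$ on it. The isomorphism \eqref{tangent} holds there with $T\mathcal W$ in place of $T\mm$.

Meanwhile, $T\mathcal W$ is stably the index bundle of the operators $\delta_A$ for the path of metrics. The space $\bb\times[0,1]$ is simply connected, so the corresponding bundle $\Lambda-r\PP_{x_s}$ has a spin structure that is canonical at both ends. The cobordism is therefore a spin cobordism. \qed

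\section{Connected sums}

In this section, $X$ and $w$ are as in Theorem \ref{product}.

\sh{a) The moduli space when the necks are long}

Choose distinct points $y_1,\dots,y_r\in X_0$ and a point $x_i\in X_i$ for each $i\geq1$. Give each summand a metric that is flat near these points and otherwise generic. Since $b^+(X_i)>0$ and $w_i\neq0$, this can be done so that every anti-self dual connection with Stiefel--Whitney class $w_i$ is irreducible and regular. (See \cite[Section 4.3]{DK} and \cite[Section 2]{KM1}.)

Delete the marked points, and change the metrics conformally to get manifolds $X_i^*$ with cylindrical ends. Cut the ends off at length $R$ and join them, $y_i$ to $x_i$. The result is a metric on $X$ with $r$ necks isometric to $[-R,R]\times S^3$. Let $t$ denote the coordinate along a neck. Place the base point $x$ in $X_0$, away from the necks.

If $d(w_i)=0$, let $P_i\to X_i$ be the bundle with $w_2(P_i)=w_i$ and $d(P_i)=0$, and let $\mm_i$ be its finite moduli space.

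\begin{lem}\label{neck}
When $R$ is large, the metric on $X$ is admissible. If some $d(w_i)\neq0$, then $\mm$ is empty. Otherwise, $\mm$ is a disjoint union of copies of $SO(3)^r$, one for each element of $\mm_0\times\dots\times\mm_r$.
\end{lem}

\begin{proof}
Take a sequence of anti-self dual connections, with $R\to\infty$, on a bundle $P'$ with $w_2(P')=w$ and $d(P')\leq3r$. Only finitely many such bundles have non-negative energy. A subsequence converges, in the sense of Uhlenbeck, to anti-self dual connections on bundles $P_i'\to X_i$ with $w_2(P'_i)=w_i$. An integer charge $k\geq0$ is lost at points and along the necks. By \eqref{dim},
\[
d(P')=\sum_{i=0}^r d(P'_i)+3r+8k.
\]
Regularity gives $d(P'_i)\geq0$. Hence $P'=P$, $k=0$, and every $d(P_i')=0$.

The limit is thus a collection of isolated, irreducible, regular solutions, and no charge is lost. In this situation the gluing theorem for connected sums \cite[Sections 7.2 and 7.3]{DK} asserts that, for large $R$, the nearby solutions are irreducible and regular, and are parametrized by one copy of $SO(3)$ for each neck.
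\end{proof}

If $\mm$ is empty, both sides of the formula in Theorem \ref{product} vanish. So fix connections $A_i\in\mm_i$, and let $N$ be the corresponding component of $\mm$. Fix frames for $P_0$ at $x,y_1,\dots,y_r$, and for $P_i$ at $x_i$. A point of $N$ is then a tuple $g=(g_1,\dots,g_r)\in SO(3)^r$, where $g_i$ is the map from $P_i|_{x_i}$ to $P_0|_{y_i}$ that is used for the gluing.

The frame at $x$ trivializes $\PP_x|_N$. Trivialize $TN$ by
\begin{equation}\label{right}
\dot g\mapsto(\dot g_1g_1^{-1},\dots,\dot g_rg_r^{-1})\in\mathfrak{so}(3)^r .
\end{equation}

\sh{b) The spin structure on the space of gluing parameters}

\begin{prop}\label{framing}
When $R$ is large, the canonical spin structure on $TN-r\PP_x$ is the one defined by the two trivializations just given.
\end{prop}

\begin{proof}
The plan is to include $N$ in a simply connected family of connections and to compute the index bundle over the whole family. There are five steps.

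\step{Step 1} Let $i\geq1$, and let $\bb_i$ be the version of $\bb$ for $P_i$. By Proposition \ref{index}, the frame bundle of $\PP_{x_i}\to\bb_i$ is simply connected. So there is a smooth family of irreducible connections on $X_i$, parametrized by a sphere $S_i\cong S^2$ and containing $A_i$, over which $\PP_{x_i}$ is non-trivial. Let $Z_i\to S_i$ be its frame bundle, and put $Z=Z_1\times\dots\times Z_r$. Then $Z$ is closed and simply connected. One fiber of
\[
Z\to S_1\times\dots\times S_r
\]
is the space $SO(3)^r$ of gluing parameters for $A_1,\dots,A_r$.

In radial gauge about the marked points, $A_0$ and the connections in these families are $O(e^{-2s})$ at distance $s$ along an end. Cut them off so that they are trivial where $s\geq R/2$, and glue them by means of the frames. For large $R$ the results are irreducible, so this defines a map $\varphi\colon Z\to\bb$. The connection on $X_0$ is the same at all points of $Z$. Thus the fixed frames of $P_0$ trivialize $\varphi^*\PP_x$, and they also trivialize the bundle over the middle of each neck.

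\step{Step 2} Fix a small $\varepsilon>0$. Let $\rho$ be the function that equals $\cosh(\varepsilon t)$ on the necks and is constant elsewhere, smoothed near $t=\pm R$. Replace $\delta_A$ by
\[
\delta_A^\rho a=\big(\rho^{-2}d_A^*(\rho^2a),\ d_A^+a\big),
\]
and measure each form $a$ by the Sobolev norms of $\rho a$. A deformation of $\rho$ to a constant joins $\delta^\rho_A$ to $\delta_A$ through elliptic operators. If $A\in\mm$, then each of these operators is surjective, and its kernel is canonically $T_A\mm$. So $\delta^\rho$ can be used to compute both $\Lambda$ and its identification with $T\mm$.

As $R\to\infty$, the operators over $Z$ have limits of two kinds. On each $X_i^*$, the limit is the analogous operator with a weight that decays as $e^{-\varepsilon s}$ along the ends. Denote its index bundle by $\Lambda_i^*$. For $i\geq1$, this is a virtual bundle over $S_i$, and for $i=0$ it is a fixed virtual vector space.

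In the middle of each neck, the limit is the operator for the product connection on $\R\times S^3$ with weight $\cosh(\varepsilon t)$. This operator is the direct sum of its parts on the forms $f(t)\,dt$ and on their orthogonal complement. On the complement, the unweighted operator is invertible because $H^1(S^3;\R)=0$. So is the weighted one, if $\varepsilon$ is small. On the forms $f(t)\,dt$, the operator is $f\mapsto-\rho^{-2}(\rho^2f)'$. It follows that the limit is surjective, with kernel
\begin{equation}\label{kernel}
\big\{\,\xi\cosh^{-2}(\varepsilon t)\,dt\ :\ \xi\in\mathfrak{so}(3)\,\big\}.
\end{equation}

After conjugation by the weight, all of these limits are asymptotic on their ends to invertible, translation invariant operators. Indeed, the weight moves the zero eigenvalue on $S^3$ to $\pm\varepsilon$. The linear gluing theorem for non-degenerate ends \cite[Section 3.3]{D4} therefore applies, uniformly over the compact space $Z$. It says the following. Add finite dimensional spaces to the domains, if necessary, to make the limits surjective. Then, for large $R$, the glued operator has a right inverse that is bounded independently of $R$. Moreover, cutting off and projecting identifies the sum of the kernels of the limits with the kernel of the glued operator. The result here is an isomorphism
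\begin{equation}\label{split}
\varphi^*\Lambda\cong\Lambda_0^*\oplus\dots\oplus\Lambda_r^*\oplus\mathfrak{so}(3)^r ,
\end{equation}
in which the last summand is the product bundle given by \eqref{kernel}.

\step{Step 3} This step proves that the limit operator on $X_i^*$ is invertible at $A_i$, and that $w_2(\Lambda_i^*)=0$.

Consider the limit operator at an anti-self dual connection $A$. A pair $(f,\omega)$ lies in the kernel of its weighted adjoint when
\[
d_Af+\rho^{-2}d_A^*(\rho^2\omega)=0 .
\]
The two terms are orthogonal, since $d_A^+d_A=0$, so both vanish. Thus $f$ is covariantly constant, and $\rho^2\omega$ is a square integrable, $d_A$--closed, self-dual form. The conditions on $\rho^2\omega$ are conformally invariant, and such a form extends over the deleted points. So the cokernel is $H^0_A$ whenever $H^2_A=0$ on the closed manifold.

Apply this first to the product connection on $S^4$, with one point deleted. The cokernel is $\mathfrak{so}(3)$. The version of \eqref{split} for $S^4\#S^4=S^4$ shows that the index $\iota$ of the limit operator satisfies $2\iota+3=-3$. Hence $\iota=-3$, and the kernel is zero.

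Next apply Step 2 to $X_i=X_i\#S^4$, extending each connection over $S^4$ as the product connection with fiber $P_i|_{x_i}$. This needs no choice of frame, so it can be done over $S_i$. The neck contributes $\PP_{x_i}$ to the index bundle, and $S^4$ contributes $-\PP_{x_i}$. Therefore $\Lambda_i^*$ is isomorphic to the restriction to $S_i$ of the index bundle of the closed manifold $X_i$. It has rank zero. Since $b^+(X_i)$ is odd, Proposition \ref{index} gives $w_2(\Lambda_i^*)=0$. The same argument, with $r$ copies of $S^4$, shows that $\Lambda_0^*$ has rank zero.

Finally, $H^0_{A_i}=H^2_{A_i}=0$. So the limit operator at $A_i$ is surjective with index zero, and hence invertible.

\step{Step 4} By \eqref{split}, the bundle $\varphi^*(\Lambda-r\PP_x)$ is the sum of the trivialized bundle $\mathfrak{so}(3)^r-r\varphi^*\PP_x$ and the pull-back of a virtual bundle on $S_1\times\dots\times S_r$. The latter bundle is spin, by Step 3. Pulling back a spin structure gives one on $\varphi^*(\Lambda-r\PP_x)$. Since $Z$ is simply connected, this must be the canonical one.

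A structure pulled back from $S_1\times\dots\times S_r$ is constant along the fiber $SO(3)^r$. Write $A(g)$ for the glued connections on this fiber. By Step 3, each $\delta^\rho_{A(g)}$ is surjective, and its kernel is trivialized by cutting off and projecting the forms in \eqref{kernel}. The conclusion is that the canonical spin structure on the fiber is defined by this trivialization together with that of $\PP_x$.

\step{Step 5} It remains to pass from $A(g)$ to the true solutions. The weighted norm of $F^+_{A(g)}$ is $O(e^{-(1-\varepsilon)R})$. The right inverse from Step 2 is uniformly bounded, and so is the quadratic term in the equation, because $\rho\geq1$. The implicit function theorem thus gives anti-self dual connections $A(g)+a(g)$, where $a(g)$ and its first derivatives in $g$ have weighted norm $O(e^{-R/2})$. This is one of the usual constructions of the gluing map $SO(3)^r\to N$. Along the segment from $A(g)$ to $A(g)+a(g)$, the operators remain surjective, and the cut-off forms from \eqref{kernel} continue to project to a basis of the kernel.

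Now vary $g_i$, with $\dot g_ig_i^{-1}=\xi$. Let $\gamma$ be a function of $t$ that goes from $0$ to $1$ within the flat part of the $i$th neck. Use the gauge transformations generated by $\gamma\xi$ on the neck to identify the varying bundles. The derivative of $A(g)$ is then $\xi\,d\gamma$, up to a fixed sign. Choose $\gamma$ so that $d\gamma$ is a constant multiple of the cut-off of $\cosh^{-2}(\varepsilon t)\,dt$. Then the derivative of the gluing map carries the trivialization \eqref{right} to the trivialization of Step 4, up to a constant factor and an error that tends to zero as $R\to\infty$. The two trivializations therefore define the same spin structure.
\end{proof}

\sh{c) Proof of Theorem \ref{product}}

By Lemma \ref{neck}, the number of components of $\mm$ is $\prod_iD_{X_i}(w_i)$ mod $2$. So it suffices to show that each component $N$ contributes $\det(\langle w_i,\alpha_j\rangle)$. This is done with explicit families of connections on $S^2$.

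\step{Step 1} Let $\alpha$ be a class with $\langle w,\alpha\rangle=0$, and set
\[
I(\alpha)=\{\,i\in\{0,\dots,r\}:\langle w_i,\alpha\rangle=1\,\}.
\]
This set has an even number of elements, so it is empty or a pair.

Choose a tree in the $X_0$ side of $X$ that joins $x$ to the middle of each neck. Trivialize $P_0$ over it, compatibly with the chosen frames. Choose disjoint discs $\Delta_0,\dots,\Delta_r\subset S^2-\{\infty\}$, with centers $z_0,\dots,z_r$. Represent $\alpha$ by a map $\sigma$ with the following properties. It sends the complement of the discs into the tree. It sends $\Delta_i$ into the $X_i$ side, collapsing $\partial\Delta_i$ to a point of the tree, so as to represent the component of $\alpha$ in $H_2(X_i;\Z)$.

Set $g_0=1$. The pull-back of $\PP$ to $\{g\}\times S^2$ is then the product bundle outside the discs. Over $\Delta_i$ it is a fixed bundle, with a fixed boundary trivialization, attached by $g_i$. An $SO(3)$ bundle over a disc with a boundary trivialization is classified by its relative Stiefel--Whitney number. For $\Delta_i$ this number is $\langle w_i,\alpha\rangle$.

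The same family has a holomorphic model. Choose a line $\ell_i\subset\C^2$ for each $i\in I(\alpha)$, and let $SO(3)$ act on lines through $SU(2)$. Define a locally free subsheaf of $\oo\otimes\C^2$ by
\[
\ee_g=\{\,u\ :\ u(z_i)\in g_i\ell_i\ \text{ for all } i\in I(\alpha)\,\}.
\]
Outside the discs, this is the product bundle. Over $\Delta_i$ it is a fixed bundle attached by a lift of $g_i$. Its relative degree there is $-1$ if $i\in I(\alpha)$, and $0$ otherwise. Give the fixed bundles hermitian metrics that are standard near the boundaries of the discs. The bundles $\mathfrak{su}(\ee_g)$ then form a family isomorphic to the pull-back of $\PP$, by an isomorphism that is the identity at $\infty$. Use their Chern connections in the definition of $C$.

\step{Step 2} If $I(\alpha)$ is empty, then $\ee_g$ is trivial and the type is always zero. Suppose that $I(\alpha)=\{i,k\}$. Then $\ee_g$ is a subsheaf of $\oo\otimes\C^2$ of degree $-2$, so it is $\oo(-1)\oplus\oo(-1)$ or $\oo\oplus\oo(-2)$. These have types $0$ and $1$. The second occurs exactly when $\ee_g$ has a non-zero section, that is, when
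\begin{equation}\label{jump}
g_i\ell_i=g_k\ell_k .
\end{equation}

Let $\ell$ denote this common line. Then $L=\oo\otimes\ell$, and
\[
\nu=\Hom(\ell,\C^2/\ell)\otimes H^1(\oo(-z_i-z_k)).
\]
Suppose that the two lines in \eqref{jump} move with velocities $v_i,v_k\in\Hom(\ell,\C^2/\ell)$. The normal component of the resulting deformation of $\ee_g$ is, up to sign, the image of $(v_i,v_k)$ under the connecting map
\[
\C_{z_i}\oplus\C_{z_k}\to H^1(\oo(-z_i-z_k)).
\]
This map is onto, and its kernel is the diagonal. So, under \eqref{normal}, the normal component is
\begin{equation}\label{derivative}
\kappa\,(v_i-v_k)\in\Hom(\ell,\C^2/\ell),
\end{equation}
where $\kappa$ is a non-zero complex number that does not depend on $g$.

\step{Step 3} Suppose that the determinant vanishes. One possibility is that some $I(\alpha_j)$ is empty, and then $C\cap N$ is empty. The other is that $r=2$ and $I(\alpha_1)=I(\alpha_2)=\{i,k\}$. In that case use the same $\ell_i$ for the two classes, but different lines $\ell_k$. The two conditions \eqref{jump} are then incompatible, and again $C\cap N$ is empty.

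Suppose that the determinant is $1$. Then $I(\alpha_1)=\{0,1\}$ if $r=1$, while $I(\alpha_1)$ and $I(\alpha_2)$ are distinct pairs if $r=2$. Take all of the lines equal to a single line $\ell$. Since $g_0=1$, the conditions \eqref{jump} say that $g_i\ell=\ell$ for every $i$. By \eqref{derivative} they are jointly transverse. Hence $C\cap N$ is the torus $SO(2)^r$.

Along this torus, use the trivialization \eqref{right} of $TN$ and the fixed trivialization of $\PP_x$. Then the following hold.
\begin{itemize}
\item The tangent space to the torus is the constant subspace $\mathfrak{so}(2)^r$.
\item The velocity $v_i$ is a constant linear function of $\dot g_ig_i^{-1}$. So the maps \eqref{derivative} are constant.
\item The splitting $\PP_x=\R\oplus\Hom(\ell,\C^2/\ell)$ is constant.
\end{itemize}
Thus the isomorphism \eqref{tangent} is constant when the torus is given its translation invariant framing. By Proposition \ref{framing}, the spin structure on the torus is the one defined by that framing. It represents the non-zero element of $\Omega_r^{\mathrm{spin}}$. \qed

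\section{Implications for decompositions and diffeomorphisms}

\sh{a) Proof of Theorem \ref{unique}}

Write $H_i=H^2(E(2m_i);\Z/2)$ and $H_j'=H^2(Y_j;\Z/2)$. These give two orthogonal decompositions of $H=H^2(X;\Z/2)$. Let $\pi_j\colon H\to H'_j$ be the projections for the second one. Let $Q(w)=w^2/2\bmod2$. This is a quadratic form whose bilinear form is the mod $2$ cup product.

The space $H_i$ has dimension $24m_i-2\geq22$. Each $Y_j$ is simply connected and spin, with non-zero signature. So $\dim H'_j\geq16$ by Rokhlin's theorem, and $b^+(Y_j)>0$ by Donaldson's \cite{D1}. Thus Theorem \ref{product} applies to both decompositions.

One calculation from the literature is needed. Let $F_i$ be the fiber class of $E(2m_i)$. If $w_i\in H_i$ satisfies
\begin{equation}\label{good}
\langle w_i,F_i\rangle=1\quad\text{and}\quad Q(w_i)\equiv m_i \bmod 2,
\end{equation}
then $d(w_i)=0$, and the corresponding Donaldson invariant is $\pm1$. See \cite{K} for the $K3$ surface, and \cite{KS}, \cite{F} in general. In particular, $D_{E(2m_i)}(w_i)=1$.

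\step{Step 1} Suppose that $w=w_0+\dots+w_r$, where each $w_i$ satisfies \eqref{good}. Suppose also that every $\pi_jw$ is non-zero. Then
\begin{equation}\label{star}
\pi_jw_i\in\{0,\pi_jw\}\qquad\text{for all } i\text{ and } j.
\end{equation}

To see this, note that $d(w)\equiv3r$, and apply Theorem \ref{product} to the first decomposition. It shows that $q_X^w$ is a non-zero $r$--linear form on the annihilator of $w$ in $H_2(X;\Z/2)$. It also shows that the radical of this form is the common annihilator of $w_0,\dots,w_r$. Now apply the theorem to the second decomposition. The product of the invariants of the $Y_j$ must be $1$, because $q_X^w\neq0$. So the same radical is the common annihilator of $\pi_0w,\dots,\pi_rw$.

The two sets of classes therefore span the same subspace of $H$. Each $w_i$ is then a sum of some of the classes $\pi_jw$, which gives \eqref{star}.

\step{Step 2} Fix $j$. Since $\pi_j$ has rank at least $16$, it has rank at least $6$ on some $H_i$. This step proves that it vanishes on all of the others. Suppose, to the contrary, that it is non-zero on $H_k$ with $k\neq i$.

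Let $U_l\subset H_l$ be the affine hyperplane where $\langle\,\cdot\,,F_l\rangle=1$. Choose the classes $w_l\in U_l$ independently and uniformly at random, and let $w$ be their sum.
\begin{itemize}
\item Since $U_k$ spans $H_k$, the class $\pi_jw_k$ is non-zero with probability at least $1/2$.
\item The affine map $\pi_j|_{U_i}$ has rank at least $5$. So, for any given $w_k$, the class $\pi_jw_i$ avoids $0$ and $\pi_jw_k$ with probability at least $15/16$.
\item The product of the $U_l$ has codimension at most $3$ in $H$. So each $\pi_lw$ vanishes with probability at most $2^{-13}$.
\end{itemize}
Since $15/32>3\cdot2^{-13}$, there is a choice for which all of the classes
\begin{equation}\label{six}
\pi_0w,\ \dots,\ \pi_rw,\qquad \pi_jw_i,\qquad \pi_jw_k,\qquad \pi_jw_i+\pi_jw_k
\end{equation}
are non-zero.

This choice need not satisfy the quadratic conditions in \eqref{good}, but it can be corrected. There are at most six classes in \eqref{six}. For each, choose a linear functional that is non-zero on it, and regard its value as a linear function of $(w_0,\dots,w_r)$. Let $V_l\subset H_l$ be the common kernel in $H_l$ of these functions and of $\langle\,\cdot\,,F_l\rangle$. It has codimension at most $7$, so its dimension is more than half that of $H_l$. The cup product therefore does not vanish identically on $V_l$, and so $Q$ is not constant on $w_l+V_l$.

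Move each $w_l$ within $w_l+V_l$ so that \eqref{good} holds. The classes in \eqref{six} remain non-zero. Thus $\pi_jw_i$ and $\pi_jw_k$ are non-zero and distinct, in contradiction with \eqref{star}.

\step{Step 3} By Step 2, each $H'_j$ is orthogonal to all but one of the $H_i$. It is therefore contained in the remaining one. Both collections consist of $r+1$ non-zero subspaces with direct sum $H$, so they agree up to order. \qed

\sh{b) Proofs of Theorem \ref{main} and Corollary \ref{spheres}}

\begin{proof}[Proof of Theorem \ref{main}]
A diffeomorphism of $X$ preserves the orientation, because the signature is not zero. It carries the given decomposition to another decomposition into $K3$ surfaces. By Theorem \ref{unique}, it permutes the subspaces $H_i$. It also preserves $Q$, so its action lies in $O(Q)^n\rtimes S_n$.

Conversely, the permutations of the summands are realized by diffeomorphisms. An orientation preserving diffeomorphism of one summand can be isotoped to fix a ball, and then it extends over $X$. So it remains to show that the diffeomorphisms of the $K3$ surface induce all of $O(Q)$.

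This group is generated by the transvections $u\mapsto u+(u\cdot v)v$ with $Q(v)=1$. Lift such a $v$ to a primitive integral class $\tilde v$; then $\tilde v^2\equiv2\bmod4$. Primitive classes of equal square in the $K3$ lattice are equivalent under its automorphisms \cite{W1}, so there is a class $e$ with $e^2=0$ and $e\cdot\tilde v=1$. For a suitable integer $k$, the class $\tilde v+2ke$ has square $-2$. The reflection in this class is induced by a diffeomorphism \cite{M}, \cite{Bo}, and it reduces mod $2$ to the given transvection.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spheres}]
Identify homology with cohomology, and let $v$ be the mod $2$ class of the sphere. It is non-zero because $Q(v)=1$. The generalized Dehn twist in a sphere of square $-2$ is a diffeomorphism that induces the reflection in its class. Mod $2$, this is the transvection $T(u)=u+(u\cdot v)v$.

By Theorem \ref{main}, $T$ permutes the $H_i$. It fixes a non-zero vector in each of them, so it preserves each of them. Choose $i$ and $u\in H_i$ with $u\cdot v=1$. Then $v=T(u)-u$ lies in $H_i$.
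\end{proof}

\end{document}
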